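\documentclass{article}
\usepackage{stmaryrd}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ot}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
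\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{section}

\begin{document}
\title{Iwasawa's $\mu$-conjecture at the prime $5$ for a positive proportion of quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
\noindent We prove that the $\mu$-invariant of the cyclotomic $\Z_5$-extension vanishes for every quartic field which contains $\sqrt5$ and has exactly one complex place. Nothing is assumed about the class number or the splitting of $5$. These non-abelian fields form a positive proportion of all quartic fields. The result extends to their Galois closures, to composita of these with abelian fields, and to finite $5$-extensions of such composita. The proof bounds the fine Selmer group of an Artin representation by means of a congruent ordinary newform of weight three.
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime. For a number field $K$, let $K^{\cyc}$ be its cyclotomic $\Zp$-extension and let $X(K^{\cyc})$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $K^{\cyc}$. Iwasawa conjectured that $X(K^{\cyc})$ is finitely generated over $\Zp$, or in other words that its invariant $\mu_p(K)$ is zero. Ferrero and Washington \cite{FW} proved this for abelian fields. Iwasawa himself showed that the property is inherited by finite Galois $p$-extensions \cite{Iw73}, and that it holds if $K$ has a single prime above $p$ and class number prime to $p$ \cite{Iw56}. Criteria of the last kind can be tested on a given field, but they require information on its class group.

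Coates and Sujatha \cite{CS} formulated an analogous conjecture for fine Selmer groups, known as Conjecture A, and related it to Iwasawa's conjecture for division fields (see also \cite{Su}). This opens a route from $p$-adic $L$-functions of modular forms to class groups. On the analytic side, Kim and Sun \cite{KS} studied the $\mu$-invariants of these $L$-functions through the generation of homology by modular symbols with $p$-power denominators. Such a generation theorem shows that a certain measure on $\Zp^\times$ is non-zero modulo $p$, but it does not say which of the $(p-1)/2$ Teichm\"uller branches of a given parity is non-zero. He and Yan \cite{HY} obtain complete results in weight two for $p=2,3$, where there are no branches to separate, and reduce the case $p\geq5$ to a conjecture on the joint distribution of cusps. By an archimedean method, Geng and Zhai \cite{GZ} prove that the $\mu$-invariants of a fixed elliptic curve over $\Q$ vanish for all sufficiently large $p$, and Pa\c{s}ol and \c{T}urca\c{s} \cite{PT} give an averaged extension to newforms of weight two. None of these results concerns Artin representations.

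In this paper we take $p=5$. The two branches of a given parity then differ by the quadratic character of $\Q(\sqrt5)$, so they need not be separated for a representation induced from that field. This leads to the following statement (Theorem \ref{main} and Corollary \ref{quartic}): \textit{if $K$ is a quartic field with exactly one complex place and $\sqrt5\in K$, then $\mu_5(K)=0$.} It follows that Iwasawa's conjecture at $5$ holds for a positive proportion of quartic fields ordered by discriminant. To our knowledge, such a statement was not previously available for any prime $p\geq5$. We also prove a weaker result for other dihedral quartic fields (Theorem \ref{pair}), and deduce cases of Conjecture A (Corollary \ref{conjA}). We do not settle Iwasawa's conjecture in general, nor even for all quartic fields at $p=5$.

Section \ref{prelim} contains a non-vanishing criterion for modular symbols in characteristic $p$. In Section \ref{fine} we combine it with Kato's Euler system to bound fine Selmer groups of residual representations. The results on number fields are proved in Section \ref{class}, and Section \ref{remarks} explains where the method stops.

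\section{Algebraic preliminaries}\label{prelim}

Fix a finite field $\F$ of characteristic $p$ and a positive integer $N$ prime to $p$. By a \textit{symbol} we mean a function $\Phi:\PP^1(\Q)\times\PP^1(\Q)\lra\F$ such that $\Phi(r,s)+\Phi(s,u)=\Phi(r,u)$ for all $r,s,u$. The next proposition belongs to the same circle of ideas as the generation theorems of \cite{KS,HY}. We include a proof in the form that we need. It uses the standard device of spreading an ordinary symbol over subsets of $\Qp^2$ (compare \cite{GS}).

\begin{prop}\label{boundary}
Let $\Phi$ be a symbol with the following properties.
\begin{enumerate}
\item[$(a)$] There is a character $\eta:(\Z/Np)^\times\lra\F^\times$ such that $\Phi(\gamma r,\gamma s)=\eta(d)\Phi(r,s)$ for all $\gamma=\mat abcd\in\Gamma_0(Np)$.
\item[$(b)$] There is $\beta\in\F^\times$ such that $\sum_{j=0}^{p-1}\Phi\big(\frac{r+j}p,\frac{s+j}p\big)=\beta\,\Phi(r,s)$ for all $r,s$.
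\item[$(c)$] $\Phi(x,\infty)=0$ for every $x\in\Z[1/p]\setminus\Z$.
\end{enumerate}
Then $\Phi(\gamma r,r)=0$ for all $\gamma\in\Gamma_1(Np)$ and $r\in\PP^1(\Q)$.
\end{prop}

Some preparation is needed. Put
\[
\G=\Big\{\mat abcd\in\SL_2(\Z[1/p]):\ a\equiv d\equiv1,\ c\equiv0 \pmod N\Big\},
\]
and let $U$ and $U^-$ be its upper and lower unipotent subgroups. By a theorem of Vaserstein \cite{Va} (see also \cite{Li}), \textit{the group $\G$ is generated by $U$ and $U^-$}. These subgroups are dense in the corresponding unipotent subgroups of $\SL_2(\Qp)$, so $\G$ is dense in $\SL_2(\Qp)$.

Matrices act on column vectors $(x,y)\in\Qp^2$, and on $\PP^1(\Qp)$ through the coordinate $x/y$. Let $Z_0=\Zp\times(1+p\Zp)$. A \textit{cell} is a set $Z=gZ_0$ with $g\in\SL_2(\Qp)$. Its image in $\PP^1(\Qp)$ is the disc $D(Z)=g\Zp$. An element stabilizing $Z_0$ preserves both its span $\Zp^2$ and its difference set $\Zp\times p\Zp$. Hence the stabilizer of $Z_0$ is
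\[
I_1=\Big\{\mat abcd\in\SL_2(\Zp):\ c\equiv0,\ d\equiv1\pmod p\Big\}.
\]
This group is open, so $\G$ acts transitively on cells, and the stabilizer of $Z_0$ in $\G$ is $\Gamma_1(Np)$.

Choose $t\geq1$ with $p^t\equiv1\pmod N$ and $\beta^t=1$. For $0\leq j<p^{2t}$ let
\[
h_j=\begin{pmatrix}p^t&jp^{-t}\\0&p^{-t}\end{pmatrix}\in\G,\qquad\text{so that}\qquad
p^th_jZ_0=\{(x,y)\in Z_0:\ x/y\in j+p^{2t}\Zp\}.
\]
The \textit{children} of $Z=gZ_0$ are the cells $gh_jZ_0$. This family does not depend on the choice of $g\in\SL_2(\Qp)$, because $I_1$ acts on $\Zp$ by isometries. As $Z'$ runs over the children of $Z$, the sets $p^tZ'$ partition $Z$ and the discs $D(Z')$ partition $D(Z)$.

Finally, let $\ell_0=\{(0,y)\}$ and $\ell_\infty=\{(x,0)\}$. A cell meets each of these lines either in the empty set or in one orbit of $1+p\Zp$. The group $U$ fixes $\ell_\infty$ pointwise, and $U^-$ fixes $\ell_0$ pointwise.

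\begin{proof}[Proof of Proposition \ref{boundary}]
For a cell $Z=gZ_0$ with $g\in\G$, define $\Phi_Z(r,s)=\Phi(g^{-1}r,g^{-1}s)$. This is well defined by (a). Since $h_j^{-1}z=(z-j)/p^{2t}$, applying (b) $2t$ times gives the second of the relations
\begin{equation}\label{rel}
\Phi_{gZ}(gr,gs)=\Phi_Z(r,s)\quad(g\in\G),\qquad
\Phi_Z=\sum_{Z'\text{ child of }Z}\Phi_{Z'}.
\end{equation}
We shall determine the function $m(Z)=\Phi_Z(0,\infty)$.

Suppose first that $\infty\notin D(Z)$, and write $Z=gZ_0$ with $g\in\G$. Then $D(Z)=x+p^e\Zp$ with $x\in\Z[1/p]$ and $e\in\Z$. Put $h=\mat{p^e}x01$. The matrix $g^{-1}h$ preserves the disc $\Zp$, so it is a scalar multiple of an element of $\GL_2(\Zp)$ which is upper triangular modulo $p$. Its determinant is $p^e$. Therefore $e$ is even, and
\begin{equation}\label{iw}
\gamma=p^{-e/2}g^{-1}h\in\Gamma_0(Np).
\end{equation}
If moreover $0\notin D(Z)$, then $h^{-1}0=-x/p^e$ lies in $\Z[1/p]\setminus\Z$. By (a) and (c), we obtain $m(Z)=\Phi(\gamma h^{-1}0,\gamma\infty)=0$. Thus
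\begin{equation}\label{van}
m(Z)=0\quad\text{if }0,\infty\notin D(Z).
\end{equation}

Next suppose that $D(Z)$ contains $0$ but not $\infty$. Taking $x=0$ in \eqref{iw}, we find that $Z$ is one of the cells
\[
Z(y)=y^{-1}\Zp\times y(1+p\Zp),\qquad y\in\Qp^\times.
\]
One child of $Z(y)$ is $Z(p^{-t}y)$, and the discs of the other children avoid both $0$ and $\infty$. By \eqref{rel} and \eqref{van}, we have $m(Z(y))=m(Z(p^{-t}y))$. So for these cells, $m(Z)$ depends only on $Z\cap\ell_0$ up to multiplication by powers of $p^t$. The cells whose discs contain $\infty$ but not $0$ are the images of the $Z(y)$ under $\mat0{-1}10$. The same reasoning shows that for them $m(Z)$ depends only on $Z\cap\ell_\infty$ up to powers of $p^t$.

Now let $Z$ be arbitrary. After passing to children sufficiently many times, no disc contains both $0$ and $\infty$. At most one of the resulting cells meets $\ell_0$, and it does so in $Z\cap\ell_0$ multiplied by a power of $p^t$. The same holds for $\ell_\infty$. It follows from \eqref{rel} and \eqref{van} that
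\[
m=A+B,
\]
where $A(Z)$ depends only on $Z\cap\ell_\infty$ and $B(Z)$ depends only on $Z\cap\ell_0$. Let $\G$ act on functions of cells by $(gA)(Z)=A(g^{-1}Z)$. Then $A$ is fixed by $U$ and $B$ is fixed by $U^-$.

For $g\in\G$, let $c(g)$ be the function $Z\mapsto\Phi_Z(g\infty,\infty)$. By \eqref{rel}, this is a $1$-cocycle. If $g\in U$, then $c(g)=0=A-gA$. If $g\in U^-$, then $g0=0$, and so
\[
c(g)=m-gm=A-gA.
\]
Two cocycles which agree on generators are equal. By Vaserstein's theorem, $c(g)=A-gA$ for every $g\in\G$. Taking $g=\gamma\in\Gamma_1(Np)$ and evaluating at $Z_0$, we get $\Phi(\gamma\infty,\infty)=0$. Hence
\[
\Phi(\gamma r,r)=\Phi(\gamma r,\gamma\infty)+\Phi(\gamma\infty,\infty)+\Phi(\infty,r)=0.\qedhere
\]
\end{proof}

\section{Fine Selmer groups}\label{fine}

We write $G_K$ for the absolute Galois group of a field $K$, and $\omega$ for the mod $p$ cyclotomic character or its Teichm\"uller lift. For a number field $K$ and a finite $\F_p[G_K]$-module $W$, the fine Selmer group is
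\[
R(W/K^{\cyc})=\ker\Big(H^1(K^{\cyc},W)\lra\prod_wH^1(K^{\cyc}_w,W)\Big),
\]
where $w$ runs over the finite primes of $K^{\cyc}$. When $K=\Q$ we write simply $R(W)$.

Let $S$ be a finite set of places containing the infinite places, the primes above $p$ and the primes at which $W$ ramifies. Let $G_S(K^{\cyc})$ be the Galois group of the maximal extension of $K^{\cyc}$ unramified outside $S$. At a prime $w\nmid p$, the residue field of $K^{\cyc}$ has no extension of degree divisible by $p$, so unramified classes are locally trivial. Hence $R(W/K^{\cyc})$ is also the subgroup of $H^1(G_S(K^{\cyc}),W)$ of classes which are trivial at the primes above $S$. There are only finitely many such primes.

\begin{lem}\label{devissage}
If $R(W')$ is finite for every composition factor $W'$ of $W$, then $R(W)$ is finite.
\end{lem}

\begin{proof}
Consider an exact sequence $0\to W'\to W\to W''\to0$ in which $R(W')$ and $R(W'')$ are finite. Each element of the kernel of $R(W)\to R(W'')$ comes from a class in $H^1(G_S(\Q^{\cyc}),W')$ whose restriction at each $w$ above $S$ lies in the image of the finite group $H^0(\Q^{\cyc}_w,W'')$. These classes form a group containing $R(W')$ with finite index. So $R(W)$ is finite, and the lemma follows by induction.
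\end{proof}

The aim of this section is the following theorem.

\begin{thm}\label{branches}
Let $p\geq5$, and let $W$ be an odd, absolutely irreducible, two-dimensional representation of $G_\Q$ over a finite field of characteristic $p$. Assume that
\begin{enumerate}
\item[$(a)$] the restriction of $W$ to $G_{\Qp}$ is a sum of two characters whose ratio equals $\omega^2$ on inertia;
\item[$(b)$] some $\tau\in G_{\Q(\mu_{p^\infty})}$ acts on $W$ with eigenvalues $1$ and $-1$.
\end{enumerate}
Then $R(W\ot\omega^i)$ is finite for at least one even $i$ and for at least one odd $i$.
\end{thm}

We first collect what is needed about modular forms. Fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$, where $p\geq5$. Let $f=\sum a_nq^n$ be a newform of weight $3$, level $N$ prime to $p$, and character $\varepsilon$. Let $\Op$ be the ring of integers of a sufficiently large finite extension of $\Qp$, with uniformizer $\pi$ and residue field $\F$. Let $T$ be a Galois-stable $\Op$-lattice in the representation $V(f)$ of \cite{Ka}, which is dual to the one in which arithmetic Frobenius at $\ell$ has trace $a_\ell$. We assume that $a_p$ is a unit and that $T/\pi$ is absolutely irreducible.

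For $P\in\Z[z]$ of degree at most one and $r,s\in\PP^1(\Q)$, put
\[
I^\pm(P;r,s)=\int_r^sf(z)P(z)\,dz\ \pm\int_{-r}^{-s}f(z)P(-z)\,dz.
\]
There are periods $\Omega^\pm$ such that all the numbers $I^\pm(P;r,s)/\Omega^\pm$ are algebraic and lie in $\Op$, and such that for each sign at least one of them is a unit (see \cite{AS,MTT}). Up to the customary power of $2\pi i$, these are the canonical periods of \cite{Vat}. Write $[x]^\pm=I^\pm(1;x,\infty)/\Omega^\pm$, and let $\alpha$ be the unit root of $X^2-a_pX+\varepsilon(p)p^2$. By \cite[Chapter I, \S10]{MTT}, the formula
\begin{equation}\label{measure}
\nu^\pm(a+p^n\Zp)=\alpha^{-n}\Big[\frac a{p^n}\Big]^\pm-\varepsilon(p)\,p\,\alpha^{-n-1}\Big[\frac a{p^{n-1}}\Big]^\pm\qquad(p\nmid a,\ n\geq1)
\end{equation}
defines an even measure $\nu^+$ and an odd measure $\nu^-$ on $\Zp^\times$. The algebra $\Lambda=\Op\ps{\Zp^\times}$ is a product of $p-1$ power series rings, its \textit{branches}, indexed by the characters $\omega^j$. The $p$-adic $L$-function $\nu=\nu^++\nu^-\in\Lambda$ agrees with $\nu^+$ on the even branches and with $\nu^-$ on the odd ones.

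\begin{prop}\label{analytic}
The element $\nu$ is non-zero modulo $\pi$ on at least one even branch and on at least one odd branch.
\end{prop}

\begin{proof}
Fix a sign. We must show that $\nu^\pm\not\equiv0\pmod\pi$. Following \cite{AS}, we consider the symbol
\[
\Phi(r,s)=I^\pm(1;r,s)/\Omega^\pm\bmod\pi.
\]
For $\gamma=\mat abcd\in\Gamma_0(N)$, a change of variable gives
\begin{equation}\label{transf}
I^\pm(1;\gamma r,\gamma s)=\varepsilon(d)\,I^\pm(cz+d;r,s).
\end{equation}
Thus $\Phi$ satisfies condition (a) of Proposition \ref{boundary}, with $\eta(d)=\varepsilon(d)d$. Moreover $\Phi\neq0$. Indeed, if $\Phi$ were zero, then \eqref{transf} with $\gamma=\mat10N1$ would show that $\pi$ divides $I^\pm(P;r,s)/\Omega^\pm$ for $P=1$ and for $P=Nz+1$, and hence for every $P$.

For a prime $\ell\nmid N$, the Hecke relation reads
\begin{equation}\label{hecke}
a_\ell\,\Phi(r,s)=\sum_{j=0}^{\ell-1}\Phi\Big(\frac{r+j}\ell,\frac{s+j}\ell\Big)+\varepsilon(\ell)\,\ell\,\Phi(\ell r,\ell s).
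\end{equation}
When $\ell=p$ the last term vanishes, which gives condition (b).

Suppose that $\nu^\pm\equiv0\pmod\pi$. By \eqref{measure}, condition (c) holds too. Proposition \ref{boundary} then shows that $\Phi(r,s)$ depends only on the $\Gamma_1(Np)$-orbits of $r$ and $s$. Let $\ell\equiv1\pmod{Np}$ be prime. The cusps $(r+j)/\ell$ and $\ell r$ lie in the orbit of $r$, as one sees by comparing numerators and denominators modulo $Np$ (see \cite[Proposition 3.8.3]{DS}). So \eqref{hecke} gives $a_\ell\equiv2\pmod\pi$.

By Chebotarev's theorem, every element of $G_{\Q(\mu_{Np})}$ acts on $T/\pi$ with characteristic polynomial $(X-1)^2$. This normal subgroup therefore acts through a $p$-group, and has a non-zero fixed vector. By irreducibility it acts trivially. The image of $G_\Q$ is then abelian, which contradicts absolute irreducibility.
\end{proof}

Let $L_\infty=\Q(\mu_{p^\infty})$, and identify $\Gal(L_\infty/\Q)$ with $\Zp^\times$. Let
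\[
\Sel_\infty(T)\subseteq H^1(L_\infty,T\ot\Qp/\Zp)
\]
be the Selmer group of \cite[\S17.3]{Ka}. Up to a Tate twist, it is the direct limit of the Bloch--Kato Selmer groups over the fields $\Q(\mu_{p^n})$. Its Pontryagin dual is denoted $\mathfrak X(T)$.

\begin{thm}[Kato]\label{kato}
Let $f$ and $T$ be as above. Suppose that $T/(\sigma-1)T$ is free of rank one over $\Op$ for some $\sigma\in G_{L_\infty}$. Then $\mathfrak X(T)$ is a finitely generated torsion $\Lambda$-module, and on each branch its characteristic ideal contains the $p$-adic $L$-function of $f$, normalized by the canonical periods.
\end{thm}

This is \cite[Theorem 17.4(1),(3)]{Ka}, with three points of explanation.

First, Kato states part (3) under the hypothesis that the Galois image contains $\SL_2(\Zp)$. His proof uses this only to obtain the irreducibility of $T/\pi$ and the existence of $\sigma$. Irreducibility implies that the stable lattices are homothetic and that the first Iwasawa cohomology group is free \cite[Theorem 12.4(3)]{Ka}, so that the zeta elements are integral \cite[Theorem 12.6 and \S13.14]{Ka}. The two conditions together are the hypotheses of the integral Euler system bound \cite[Theorem 13.4(3)]{Ka}. This observation is due to Skinner \cite[\S2.5]{Sk}.

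Second, Kato's periods are defined by a differential and a Betti class which are \textit{good} for a stable lattice \cite[\S17.5]{Ka}. Take the lattice given by the Hecke eigenspace in integral parabolic cohomology. Since $p\nmid N$ and the weight is less than $p$, the integral comparison theorem applies \cite{FJ}, \cite[\S1]{DFG}. It identifies the last step of the filtration on the associated Fontaine--Laffaille module with the forms in the eigenspace that have integral $q$-expansion. In the ordinary case, this step maps isomorphically onto the Fontaine--Laffaille module of the ramified quotient. The normalized newform is therefore good, and the resulting periods are the canonical ones. The Atkin--Lehner operator is invertible over $\Op$, so passing between $f$ and its complex conjugate changes them only by units.

Third, conventions for the $p$-adic $L$-function differ by units, by cyclotomic twists and by the inversion of $\Zp^\times$. These operations preserve divisibility by $\pi$, and they permute the branches by a map $j\mapsto\pm j+c$. They have no effect on an assertion about one branch of each parity.

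\begin{proof}[Proof of Theorem \ref{branches}]
Extending the field of coefficients does not affect the conclusion. The characters in (a) restrict to powers of $\omega$ on inertia. Hence some twist of the dual of $W$ by a power of $\omega$ restricts to $1\oplus\omega^2$ on inertia, and has Serre weight $3$. By Serre's conjecture, proved by Khare and Wintenberger \cite{KW}, this twist arises from a newform $f$ of weight $3$ and level prime to $p$. The form is ordinary, since otherwise its residual representation would be irreducible on $G_{\Qp}$ \cite[Theorem 2.6]{Ed}. The hypotheses and the conclusion are unchanged when $W$ is twisted by a power of $\omega$, so we may assume that $W=T/\pi$.

Let $\sigma$ be the prime-to-$p$ part of $\tau$ in the procyclic group that $\tau$ generates. It acts on $W$ as $\tau$ does. The kernel of $\GL_2(\Op)\to\GL_2(\F)$ is pro-$p$, so $\sigma$ acts on $T$ as an involution with eigenvalues $1$ and $-1$. Since $p$ is odd, $T/(\sigma-1)T$ is free of rank one. By Theorem \ref{kato} and Proposition \ref{analytic}, there are an even branch and an odd branch on which $\mathfrak X(T)$ is finitely generated over $\Op$. Equivalently, the $\omega^{-i}$-eigenspace of $\Sel_\infty(T)[\pi]$ under $\Gal(L_\infty/\Q^{\cyc})$ is finite for some even $i$ and for some odd $i$.

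The map
\[
H^1(L_\infty,W)\lra H^1(L_\infty,T\ot\Qp/\Zp)[\pi]
\]
has finite kernel. It sends $R(W/L_\infty)$ into $\Sel_\infty(T)$. Indeed, $L_\infty$ has finitely many primes above $S$, so each element of $R(W/L_\infty)$ comes from an everywhere locally trivial class over some $\Q(\mu_{p^n})$. Finally, $[L_\infty:\Q^{\cyc}]$ is prime to $p$, and so restriction identifies $R(W\ot\omega^i)$ with the $\omega^{-i}$-eigenspace of $R(W/L_\infty)$. The theorem follows.
\end{proof}

\begin{cor}\label{five}
Let $p=5$, let $W$ be as in Theorem \ref{branches}, and let $\chi_5$ be the quadratic character of $\Q(\sqrt5)$. Then at least one of $R(W)$ and $R(W\ot\chi_5)$ is finite. If $W\cong W\ot\chi_5$, then $R(W\ot\omega^i)$ is finite for every $i$.
\end{cor}

\begin{proof}
The character $\omega$ has order $4$, and $\omega^2=\chi_5$.
\end{proof}

\section{From fine Selmer groups to class groups}\label{class}

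We begin with a well-known translation (compare \cite[\S3]{CS}).

\begin{lem}\label{translate}
For a number field $K$, one has $\mu_p(K)=0$ if and only if $R(\Ind_K^\Q\F_p)$ is finite.
\end{lem}

\begin{proof}
By Shapiro's lemma, $R(\Ind_K^\Q\F_p)$ is a direct sum of $[K\cap\Q^{\cyc}:\Q]$ copies of $R(\F_p/K^{\cyc})$. The latter group is $\Hom(X',\F_p)$, where $X'$ is the quotient of $X(K^{\cyc})$ by the decomposition groups above $p$. These decomposition groups are procyclic and finite in number. So $X(K^{\cyc})$ is finitely generated over $\Zp$ if and only if $X'$ is. By Nakayama's lemma, this is equivalent to the finiteness of $X'/p$.
\end{proof}

In particular, the Ferrero--Washington theorem implies that $R(\psi)$ is finite for every character $\psi:G_\Q\lra\F^\times$. Indeed, $\psi$ has order prime to $p$, and so it is a direct summand of $\Ind_K^\Q\F$, where $K$ is the cyclic field that it cuts out.

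From now on, $p=5$. We call a Galois extension $L/\Q$ an \textit{odd dihedral octic field} if its Galois group is dihedral of order $8$ and complex conjugation is not central. The maximal abelian subfield $L_0$ of $L$ is biquadratic. We write $\rho_L$ for the two-dimensional irreducible representation of $\Gal(L/\Q)$ over $\F_5$. It is odd and absolutely irreducible, and its projective image is $\Gal(L_0/\Q)$.

\begin{lem}\label{hyp}
Let $L$ be an odd dihedral octic field such that $5$ ramifies in $L_0$. For every character $\psi:G_\Q\lra\F^\times$, the representation $\rho_L\ot\psi$ satisfies the hypotheses of Theorem \ref{branches}.
\end{lem}

\begin{proof}
The inertia group at $5$ in $\Gal(L/\Q)$ is cyclic of order dividing $4$. Frobenius acts on it by the fifth power, that is, trivially. The decomposition group is therefore abelian of exponent dividing $4$, and $\rho_L$ restricts to a sum of two characters. Their ratio has order at most two. It is ramified because $5$ ramifies in $L_0$, and so it equals $\omega^2$ on inertia. This proves (a).

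For (b), put $H=G_{\Q(\mu_{5^\infty})}$ and $\theta=\det\rho_L$. Any element on which $\theta$ is $-1$ acts in $\rho_L$ with eigenvalues $1$ and $-1$. So it suffices to find $\tau\in H$ with $\theta(\tau)=-1$ and $\psi(\tau)=\pm1$.

Suppose that there is no such element. Then $\theta|_H$ is trivial on the kernel of $\psi^2|_H$, so it is a power of $\psi^2|_H$. Hence $\theta=\psi^{2k}\omega^j$ for some integers $k$ and $j$. Evaluating at complex conjugation shows that $j$ is odd. On the inertia group at $5$, however, $\psi$ is a power of $\omega$, and the quadratic character $\theta$ is an even power of $\omega$. This forces $j$ to be even, a contradiction.
\end{proof}

\begin{thm}\label{main}
Let $L$ be an odd dihedral octic field containing $\sqrt5$. Let $F$ be an abelian number field, and let $M/LF$ be a finite Galois extension of $5$-power degree. Then $\mu_5(K)=0$ for every subfield $K$ of $M$.
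\end{thm}

\begin{proof}
The Galois closure of $M$ over $\Q$ is again a $5$-extension of $LF$, so we may assume that $M/\Q$ is Galois. Let $\F$ be a finite splitting field of characteristic $5$ for $\Gal(M/\Q)$. By Lemmas \ref{translate} and \ref{devissage}, it is enough to show that $R(W)$ is finite for every irreducible $\F[\Gal(M/\Q)]$-module $W$.

The normal $5$-subgroup $\Gal(M/LF)$ acts trivially on $W$. The group $\Gal(LF/\Q)$ embeds in $\Gal(L/\Q)\times\Gal(F/\Q)$, so $W$ is a constituent of the restriction of an irreducible representation of this product. Hence $W$ is either a character, or of the form $\rho_L\ot\psi$ for a character $\psi$. Characters were dealt with above.

Since $\sqrt5\in L_0$, the prime $5$ ramifies in $L_0$, and Lemma \ref{hyp} applies to $\rho_L\ot\psi$. Furthermore, $\chi_5$ is a character of $\Gal(L/\Q)$, and this group has only one irreducible representation of dimension two. Therefore $\rho_L\cong\rho_L\ot\chi_5$. By Corollary \ref{five}, $R(\rho_L\ot\psi)$ is finite.
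\end{proof}

\begin{cor}\label{quartic}
If $K$ is a quartic field with exactly one complex place and $\sqrt5\in K$, then $\mu_5(K)=0$. In particular, there is $c>0$ such that for all large $Y$, the equality $\mu_5(K)=0$ holds for a proportion at least $c$ of the quartic fields $K$ with $|\mathrm{disc}\,K|\leq Y$.
\end{cor}

\begin{proof}
Put $k=\Q(\sqrt5)$. Then $K=k(\sqrt\delta)$ for some $\delta\in k$ of negative norm. The field $K$ has both real and complex places, so it is not Galois over $\Q$. Its Galois closure $L$ is thus dihedral of order $8$. Complex conjugation permutes the four embeddings of $K$ as a transposition, and so it is not central. The first assertion now follows from Theorem \ref{main}.

The field $k$ has class number one and a unit of norm $-1$. So every squarefree ideal $\mathfrak a$ of its ring of integers has a generator $\delta$ of negative norm. The field $k(\sqrt\delta)$ has absolute discriminant at most $400\,\mathrm N\mathfrak a$, and each isomorphism class of fields arises from at most two ideals. The number of squarefree ideals of norm at most $Y/400$ is $\gg Y$. On the other hand, the total number of quartic fields of absolute discriminant at most $Y$ is $O(Y)$, by the work of Bhargava \cite{Bh} and of Cohen, Diaz y Diaz and Olivier \cite{CDO}.
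\end{proof}

When the Galois closure does not contain $\sqrt5$, the same method treats one field out of two.

\begin{thm}\label{pair}
Let $k$ be a quadratic field and let $K=k(\sqrt\delta)$ be a quartic field. Suppose that $k$ is imaginary or that $\mathrm N_{k/\Q}\delta<0$. Suppose also that $5$ ramifies in $k(\sqrt{\mathrm N_{k/\Q}\delta})$. Then $\mu_5$ vanishes for at least one of $k(\sqrt\delta)$ and $k(\sqrt{5\delta})$.
\end{thm}

\begin{proof}
If $K/\Q$ is Galois, then it is abelian and we may apply \cite{FW}. Otherwise its Galois closure $L$ is dihedral of order $8$, with $L_0=k(\sqrt{\mathrm N_{k/\Q}\delta})$, and $\rho_L$ is induced from the quadratic character of $K/k$. The first hypothesis says that complex conjugation has trace zero in $\rho_L$, so $L$ is odd. We have
\[
\Ind_{k(\sqrt\delta)}^\Q\F_5=\Ind_k^\Q\F_5\oplus\rho_L,\qquad
\Ind_{k(\sqrt{5\delta})}^\Q\F_5=\Ind_k^\Q\F_5\oplus(\rho_L\ot\chi_5).
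\]
The assertion follows from Lemma \ref{hyp}, Corollary \ref{five} and Lemma \ref{translate}.
\end{proof}

Recall that Conjecture A for an elliptic curve $E/K$ asserts that the Pontryagin dual of the fine Selmer group of $E[p^\infty]$ over $K^{\cyc}$ is finitely generated over $\Zp$. When $K(E[p^\infty])/K$ is a pro-$p$ extension, it is equivalent to $\mu_p(K)=0$ by \cite[Theorem 3.4]{CS}.

\begin{cor}\label{conjA}
Let $K$ be a field as in Theorem \ref{main}. Then Conjecture A holds at $5$ for every elliptic curve over $K$ with a $K$-rational point of order $5$.
\end{cor}

\begin{proof}
Put $K'=K(\mu_5)$. The group $G_{K'}$ acts unipotently on $E[5]$, so $K'(E[5^\infty])/K'$ is pro-$5$. Theorem \ref{main}, applied to $F(\mu_5)$ and $M(\mu_5)$, gives $\mu_5(K')=0$. Thus Conjecture A holds over $K'$. Since $[K':K]$ is prime to $5$, the fine Selmer group over $K^{\cyc}$ injects into the one over $K'^{\cyc}$.
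\end{proof}

\section{Concluding remarks}\label{remarks}

\begin{remark}
Two features of Theorem \ref{main} are essential to the proof. The representation $\rho_L$ must be odd in order to come from a modular form, so totally real and CM dihedral octic fields are not covered. Also, twisting by $\omega^2$ can preserve a two-dimensional representation only if $\omega^4=1$, as one sees from determinants. For $p\geq7$, Theorem \ref{branches} still produces a good twist of each parity, but we cannot say which twist it is.
\end{remark}

\begin{remark}
To obtain $\mu_5=0$ for both fields in Theorem \ref{pair} by this method, one would need to know that $\nu^\pm\bmod\pi$ is never an eigenvector for translation by $\sqrt{-1}\in\Z_5^\times$. This is a question of the kind addressed by the joint surjectivity conjecture of He and Yan \cite[Conjecture 1.2]{HY} in two coordinates. Proposition \ref{boundary} does not answer it.
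\end{remark}

\end{document}
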